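# Characters of all simple highest weight modules over symmetrizable Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the character and the homology $H_*(\mathfrak n^-,L)$ of every simple highest weight module $L$ over every symmetrizable Kac–Moody algebra, with no hypothesis on the highest weight. The answer is a finite recursion of Kazhdan–Lusztig type, whose new ingredient is a rule for imaginary roots. We also prove the multiplicity formula at the critical level conjectured by Feigin and Frenkel.

## 1. Introduction

### 1.1 Known results

Fiebig [F1] describes blocks of category $\mathcal O$ by sheaves on moment graphs. He has to exclude the *critical hyperplanes*, that is, the Kac–Kazhdan hyperplanes [KK] of imaginary roots.

The known general character formulas have the same limitation. After the proofs of the Kazhdan–Lusztig conjecture by Beilinson–Bernstein and Brylinski–Kashiwara, work of Kashiwara, Tanisaki and Casian treated Weyl group translates of dominant weights [KT1] and all non-critical weights of affine algebras [KT2]. Fiebig [F2] treated non-critical blocks containing a dominant or an antidominant weight.

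For affine algebras at the critical level, characters are known in these cases:

- generic weights (the Kac–Kazhdan conjecture; see [Ku, G]);
- weights that are dominant integral for the finite root system [A];
- subgeneric blocks, by Arakawa and Fiebig [AF], who also found the multiplicities of antidominant simple modules.

Localization theorems for regular integral central character are proved in [FG, RY]. The Feigin–Frenkel conjecture, stated in [AF], predicts the answer for regular weights of untwisted algebras. I recall that Dhillon and Yang have announced a proof of it in lectures, but I have not seen a written account.

For indefinite algebras I know of no general formula, even conjectural, on the critical hyperplanes. Such weights are common. In a hyperbolic algebra of rank two they include every integral $\Lambda$ with $(\Lambda+\rho,\Lambda+\rho)>0$.

### 1.2 The main theorem

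Let $\mathfrak g$ be a complex symmetrizable Kac–Moody algebra with simple roots $\alpha_i$ $(i\in I)$, root lattice $Q$ and positive cone $Q_+$. Normalize the invariant form so that $(\alpha_i,\alpha_i)\in2\mathbb Z_{>0}$. Write $|\gamma|$ for the height of $\gamma\in Q_+$.

**Throughout, $M(\lambda)$ and $L(\lambda)$ denote the Verma and simple modules of highest weight $\lambda-\rho$.** Put
$$P_{\mu\lambda}(v)=\sum_k(-v)^k\dim H_k(\mathfrak n^-,L(\lambda))_{\mu-\rho}.$$
By the Euler–Poincaré principle,
$$\operatorname{ch}L(\lambda)=\sum_{\mu\le\lambda}P_{\mu\lambda}(1)\operatorname{ch}M(\mu).$$
The matrix $P$ is unitriangular, with off-diagonal entries in $v\mathbb Z[v]$. Let a bar denote $v\mapsto v^{-1}$, and define the unitriangular matrix $R$ by
$$\overline P=RP. \tag{1}$$
Then $R\overline R=1$. As in Kazhdan–Lusztig theory, $R$ determines $P$: the polynomial $P_{\mu\lambda}$ is the part of positive degree of $-\sum_{\mu<\nu\le\lambda}R_{\mu\nu}P_{\nu\lambda}$.

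Write $\operatorname{Exp}\left(\sum a_{jk}v^jz^k\right)=\prod(1-v^jz^k)^{-a_{jk}}$.

**Theorem A.** *Let $\mu<\lambda$ be arbitrary elements of $\mathfrak h^*$, and put $\gamma=\lambda-\mu$.*

**(a)** *If $(\lambda,\lambda)\ne(\mu,\mu)$, then $R_{\mu\lambda}=0$.*

**(b)** *If $\gamma=\gamma'+\gamma''$, where $\gamma',\gamma''>0$ have mutually orthogonal supports, then $R_{\mu\lambda}=R_{\lambda-\gamma',\lambda}R_{\lambda-\gamma'',\lambda}$.*

**(c)** *Suppose $(\gamma,\alpha_i)>0$. Put $s=s_i$, $a=\langle\lambda,\alpha_i^\vee\rangle$ and $b=\langle\mu,\alpha_i^\vee\rangle$. Then*
$$R_{\mu\lambda}=\begin{cases}
R_{s\mu,s\lambda}+(v-v^{-1})R_{\mu,s\lambda}&\text{if }a\in\mathbb Z\text{ and }a>0>b,\\
vR_{s\mu,s\lambda}&\text{if }ab=0,\\
R_{s\mu,s\lambda}&\text{otherwise.}\end{cases}$$

*If none of (a)–(c) applies, then one of the following holds.*

**(d)** *$(\gamma,\gamma)<0$. Then $R_{\mu\lambda}=(v-v^{-1})h$, where*
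$$h\in\mathbb Z_{\ge0}[v],\qquad h(1)=\sum_{n\mid\gamma}\operatorname{mult}(\gamma/n).$$

**(e)** *$\gamma$ is a multiple of the minimal imaginary root $\delta$ of an affine subdiagram, and $(\lambda,\delta)=0$. Then*
$$\sum_{n\ge0}R_{\lambda-n\delta,\lambda}z^n=\operatorname{Exp}\Big((v-v^{-1})\sum_{n\ge1}h_nz^n\Big),\qquad h_n\in\mathbb Z_{\ge0}[v],\quad h_n(1)=\operatorname{mult}(n\delta).$$

*These rules determine $R$. Hence they determine the character of every $L(\lambda)$ and of every $H_k(\mathfrak n^-,L(\lambda))$.*

The last assertion follows by induction on $|\gamma|$. Rules (b) and (c) lower the height. In the remaining cases $\gamma$ has connected support and $(\gamma,\alpha_i)\le0$ for all $i$. Thus $(\gamma,\gamma)\le0$, with equality only for $\gamma=n\delta$.

Write $R_{\mu\lambda}=R^\circ+(v-v^{-1})h$. In case (d), $R^\circ=0$. In case (e), $h=h_n$ and $R^\circ$ is determined by $h_1,\dots,h_{n-1}$. The identity $R\overline R=1$ reads
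$$(v-v^{-1})(h-\overline h)=-R^\circ-\overline{R^\circ}-\sum_{\mu<\nu<\lambda}R_{\mu\nu}\overline{R_{\nu\lambda}}. \tag{2}$$
This gives all nonconstant coefficients of $h$, and the value $h(1)$ gives the constant term.

**Example.** Take the Cartan matrix $\left(\begin{smallmatrix}2&-3\\-3&2\end{smallmatrix}\right)$, and let $\lambda$ take the values $(2,-4)$ on the simple coroots. Put $\mu=s_2s_1\lambda=\lambda-2\alpha_1-2\alpha_2$. Only $\nu=s_1\lambda$ contributes to (2), and $h(1)=2$. So $h=1+v$ and $P_{\mu\lambda}=-v$. Thus $s_2s_1\lambda$ occurs in $H_1$, and the usual parity rule fails.

### 1.3 The Feigin–Frenkel conjecture

Let $\mathfrak g$ be untwisted affine, with finite root system $\Phi$. Let $\lambda$ be critical, regular and antidominant, meaning that $(\lambda,\delta)=0$ and $\langle\lambda,\alpha^\vee\rangle\notin\mathbb Z_{\ge0}$ for $\alpha\in\Phi^+$.

The integral real roots are the $\alpha+n\delta$ with $\alpha\in\Phi_\lambda=\{\alpha\in\Phi:\langle\lambda,\alpha^\vee\rangle\in\mathbb Z\}$. Their Weyl group $W_\lambda$ acts simply transitively on the alcoves cut out by the hyperplanes $\alpha+n=0$. Let $A^+$ be the fundamental alcove, and put $\pi(wA^+)=w^{-1}\lambda$. Every regular critical weight is $\pi(A)$ for some $\lambda$ and $A$.

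Let $p_{B,A}$ be Lusztig's periodic polynomials [Lu], in the notation of [So, §4]. Let $M^{\rm res}(\nu)$ be the restricted Verma module. Its character is $\prod_{k\ge1}(1-e^{-k\delta})^{\operatorname{rk}\Phi}\operatorname{ch}M(\nu)$.

**Theorem B.** *For every alcove $A$ and every critical weight $\nu$,*
$$[M^{\rm res}(\nu):L(\pi(A))]=\sum_{\pi(B)=\nu}p_{B,A}(1).$$

This is the Feigin–Frenkel formula. Summing over the fibre of $\pi$ removes the need for further regularity conditions. Singular weights and twisted algebras are covered by Theorem A.

### 1.4 Method

We replace flag varieties and moment graphs by configuration spaces. By Finkelberg–Schechtman [FS] and Etingof–Kazhdan [EK], $P$ records stalks of intersection cohomology sheaves on these spaces. Purity then expresses $R$ through the cohomology of a perverse sheaf on a torus. Purity and duality for such sheaves, and Weyl groupoid symmetries related to (c), have been used in the theory of multiple Dirichlet series [Sa, SW].

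The main new step is a vanishing theorem (§4). When no reflection lowers $\gamma$ and $(\gamma,\gamma)<0$, a single character of the torus vanishes on every boundary divisor with trivial monodromy. This forces the cohomology into one degree. The use of Mellin transforms in §§4–5 follows ideas of Gabber–Loeser [GL] and Katz.

## 2. Sheaves on configuration spaces

### 2.1 Definitions

A *parameter* is a point $x=(q,y)\in\mathbb G_m\times\mathbb G_m^I$. For $\beta=\sum\beta_i\alpha_i$ put $y^\beta=\prod y_i^{\beta_i}$ and
$$m_x(\beta)=q^{(\beta,\beta)/2}y^{-\beta},\qquad x^\beta=\big(q,(y_iq^{-(\beta,\alpha_i)})_i\big).$$

Let $\mathbb T_\lambda$ be the Zariski closure of the curve $\hbar\mapsto(e^\hbar,(e^{\hbar(\lambda,\alpha_i)})_i)$. It is a connected torus, so its points of large prime order are dense. The map $x\mapsto x^\beta$ identifies it with $\mathbb T_{\lambda-\beta}$.

Each argument below involves finitely many $\beta$. *Generic* means lying in a sufficiently small dense open subset of $\mathbb T_\lambda$, which may depend on these $\beta$. Call $\beta$ *resonant* if $2(\lambda,\beta)=(\beta,\beta)$. For generic $x$ this is equivalent to $m_x(\beta)=1$.

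Let $X_\gamma=\prod_i\operatorname{Sym}^{\gamma_i}\mathbb A^1$ be the space of configurations with $\gamma_i$ points of colour $i$. It is the quotient of $\mathbb A^{|\gamma|}$ by $S_\gamma=\prod S_{\gamma_i}$. Let $o$ be the inclusion of its origin, and let $U_\gamma$ be the open set of configurations avoiding $0$.

On configurations of distinct nonzero points, let $\mathcal E_\gamma^x$ be the rank one local system with monodromy

- $q^{(\alpha_i,\alpha_j)}$ about the divisor where points of colours $i\ne j$ meet;
- $-q^{(\alpha_i,\alpha_i)/2}$ about the discriminant of colour $i$;
- $m_x(\alpha_i)$ about the divisor where a point of colour $i$ is $0$.

For sheaves we always take $x$ of finite order. Then $\mathcal E_\gamma^x$ is a tensor product of Kummer sheaves, pulled back by resultants, discriminants and products of roots. So it also exists as a $\overline{\mathbb Q}_\ell$-sheaf over a large finite field $\mathbb F$, of characteristic greater than $\max(2,|\gamma|)$ and prime to the order of $x$. We assume that $-1$ is a $2r$-th power in $\mathbb F$, where $r$ is the order of $q$, so that signs of resultants and discriminants do not matter.

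The arrangement $\{t_a=0\},\{t_a=t_b\}$ and its flats have compatible normal crossings compactifications over $\mathbb Z$, and our local systems are tame. Hence the cohomology groups, stalks and morphisms below are the same over $\overline{\mathbb F}$ as over $\mathbb C$ (compare [BBD, §6.1]). We use the theory of weights of [BBD, §5].

Let $F_\gamma^x$ and $\mathcal L_\gamma^x$ be the intermediate extensions of $\mathcal E_\gamma^x[|\gamma|](|\gamma|/2)$ to $U_\gamma$ and $X_\gamma$. They are pure of weight $0$, and Verdier duality replaces $x$ by $x^{-1}$. Let $\mathcal M_\gamma^x$ be the extension by zero of $F_\gamma^x$ to $X_\gamma$. It is perverse.

**Factorization.** Let $\iota:X_{\gamma-\beta}\to X_\gamma$ add $\beta$ at the origin, and let $k$ be its restriction to $U_{\gamma-\beta}$. The addition map $X_\beta\times X_{\gamma-\beta}\to X_\gamma$ is étale along $\{o\}\times U_{\gamma-\beta}$. Multiplicativity of resultants gives associative factorization isomorphisms. In particular,
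$$k^*\mathcal L^x_\gamma\cong o^*\mathcal L^x_\beta\otimes F^{x^\beta}_{\gamma-\beta},\qquad k^!\mathcal M^x_\gamma\cong o^!\mathcal M^x_\beta\otimes F^{x^\beta}_{\gamma-\beta}. \tag{3}$$

**Contraction.** Our sheaves on $X_\gamma$ are equivariant for a power of the scaling action. Hence $o^*=R\Gamma$ and $o^!=R\Gamma_c$ on them.

### 2.2 Comparison with representation theory

Choose square roots of $q$ and the $y_i$. Let $\mathfrak F$ be the free algebra on generators $\theta_i$, and let $\mathfrak f$ be its quotient by the radical of Lusztig's form. Let $V^x$ be the free rank one $\mathfrak F$-module with the raising operators $\epsilon_i$ and the coaction of [FS, II, §2]. In the notation used there, $\zeta^{2i\cdot j}=q^{(\alpha_i,\alpha_j)}$ and $\zeta^{-2\langle\Lambda,i\rangle}=m_x(\alpha_i)$. Let $M^x=\mathfrak f\otimes_{\mathfrak F}V^x$ be the quantum Verma module and $L^x$ its simple quotient. All of these are $Q_+$-graded.

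We use the following results of [FS, I and II]. As stated in [FS, II, 1.1], they hold for arbitrary Cartan matrices and parameters. One applies them on ordered configurations and takes $S_\gamma$-invariants.

**(FS1)** Each face $\sigma$ of the real arrangement in the orthant $t_a\ge0$ gives an exact functor $\Phi_\sigma$ from perverse sheaves constructible along the arrangement to vector spaces. It is local near $\sigma$ and commutes with duality. Natural maps in both directions between adjacent faces give complexes computing $o^*$ and $o^!$.

**(FS2)** For the extension by zero of $\mathcal E^x_\gamma[|\gamma|]$, the first complex is the degree $\gamma$ part of the bar complex of $\mathfrak F$ with coefficients in $V^x$. The opposite maps are the coproduct and coaction. Passing to the intermediate extension replaces the factor $\mathfrak F_\beta$ of a cluster away from $0$ by $\mathfrak f_\beta$, and replaces $V^x$ by $L^x$. In particular,
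$$H^{-k}(o^*\mathcal L^x_\gamma)\cong\operatorname{Tor}^{\mathfrak f}_k(\mathbb C,L^x)_\gamma.$$

We also use [EK, Theorems 3.4 and 4.2].

**(EK)** There is a tensor equivalence from $\mathcal O[[\hbar]]$ to category $\mathcal O$ of $U_\hbar(\mathfrak g)$. It is the identity on underlying graded $\mathbb C[[\hbar]]$-modules and preserves Verma modules and irreducible modules. After inverting $\hbar$, the images of $M(\lambda)$ and $L(\lambda)$ are $M^x$ and $L^x$ for $x=(e^\hbar,(e^{\hbar(\lambda,\alpha_i)}))$.

**Lemma 2.1.** *For generic $x\in\mathbb T_\lambda$ and $\mu=\lambda-\gamma$,*
$$\dim H^{-k}(o^*\mathcal L^x_\gamma)=\dim H_k(\mathfrak n^-,L(\lambda))_{\mu-\rho}.$$

*Proof.* Choose a complex of modules with finite Verma flags that resolves $L(\lambda)$ in all weights $\ge\mu-\rho$. Its coinvariants compute the homology on the right. Those of its image under (EK) compute the corresponding Tor groups.

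For a module $Y$ with a Verma flag, $(Y/\mathfrak n^-Y)_{\mu-\rho}$ is the $(\mu-\rho)$-weight space of the largest quotient of $Y$ with all weights $\le\mu-\rho$. The equivalence preserves this description. So the dimensions of Tor and of Lie algebra homology agree at the $\mathbb C((\hbar))$-point of (EK).

That point lies over the generic point of $\mathbb T_\lambda$, and the dimensions of the Tor groups are constructible functions of $x$. Now apply (FS2). ∎

### 2.3 The matrix $R$ as a weight polynomial

For a complex $K$ of mixed Frobenius modules, put
$$w(K)=\sum_{i,j}(-1)^i\dim\operatorname{Gr}^W_jH^i(K)\,v^{-j}.$$

**Proposition 2.2.** *For generic $x\in\mathbb T_\lambda$ and $\mu=\lambda-\gamma$,*
$$P_{\mu\lambda}=w(o^*\mathcal L^x_\gamma),\qquad R_{\mu\lambda}=w\big(R\Gamma_c(U_\gamma,F_\gamma^x)\big).$$

*Proof.* The complex $o^*\mathcal L^x_\gamma=R\Gamma(\mathcal L^x_\gamma)$ has weights both $\le0$ and $\ge0$, so it is pure. Lemma 2.1 gives the first formula. By duality, $\overline{P_{\mu\lambda}}=w(R\Gamma_c(X_\gamma,\mathcal L^x_\gamma))$.

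Stratify $X_\gamma$ by the part of the configuration at $0$. By (3),
$$\overline{P_{\mu\lambda}}=\sum_{0\le\beta\le\gamma}w\big(R\Gamma_c(U_{\gamma-\beta},F^{x^\beta}_{\gamma-\beta})\big)\,P_{\lambda-\beta,\lambda}.$$
Compare with (1) and induct on $|\gamma|$. ∎

**Proof of (a) and (b).** If $\gamma$ is not resonant, $F_\gamma^x$ has monodromy $m_x(\gamma)\ne1$ along the scaling action, so its cohomology vanishes. This proves (a). Rule (b) is the Künneth formula. ∎

Inversion $t\mapsto t^{-1}$ gives a further identity. Let $\alpha_{(a)}$ be the colour of $t_a$. The exponent of $t_a$ in the local system is $-(\lambda-\rho,\alpha_{(a)})$. Inversion changes it to
$$(\lambda-\rho,\alpha_{(a)})-(\gamma-\alpha_{(a)},\alpha_{(a)})=-(-\mu-\rho,\alpha_{(a)}),$$
and preserves the exponents along the diagonals. Therefore
$$R_{\mu\lambda}=R_{-\lambda,-\mu}. \tag{4}$$

## 3. Reflections: proof of (c)

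Fix $i$ and put $s=s_i$. Let $e,f$ be the corresponding Chevalley generators, and write $\mathfrak n^-=\mathbb Cf\ltimes\mathfrak u^-$. Let $\mu,\lambda$ be any weights in one coset of $Q$, and define $a,b$ as in (c).

**Lemma 3.1.** *If $a\notin\mathbb Z$, then $P_{s\mu,s\lambda}=P_{\mu\lambda}$ and $R_{s\mu,s\lambda}=R_{\mu\lambda}$.*

*Proof.* We use the standard twisting functor. Let $Y$ be a weight module with weights in $\lambda-\rho+Q$ on which $e$ is locally nilpotent. Over $\mathfrak{sl}_2$ it is a direct sum of simple Verma modules. Let $\Theta Y$ be $Y[f^{-1}]/Y$, twisted by the Tits automorphism lifting $s$.

The functor $\Theta$ is exact. It replaces each $\mathfrak{sl}_2$-Verma summand of highest weight $\mu-\rho$ by one of highest weight $s\mu-\rho$. Also $\Theta M(\lambda)=M(s\lambda)$, generated by $f^{-1}$ applied to the highest weight vector.

So $L(s\lambda)$ is a quotient of $\Theta L(\lambda)$. This bounds the $\mathfrak{sl}_2$-Verma multiplicities of $L(s\lambda)$ by the corresponding ones of $L(\lambda)$. By symmetry they are equal, and $\Theta L(\lambda)=L(s\lambda)$.

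Since $\operatorname{ad}f$ is locally nilpotent on $\mathfrak u^-$, the functor $\Theta$ commutes with $\mathfrak u^-$-coinvariants. Hence $H_0(\mathfrak n^-,\Theta Y)_{s\mu-\rho}\cong H_0(\mathfrak n^-,Y)_{\mu-\rho}$, naturally in $Y$. Apply this to a resolution of $L(\lambda)$ by direct sums of modules with finite Verma flags. This proves the claim for $P$, and so for $R=\overline PP^{-1}$. ∎

**Lemma 3.2.** *Let $a\in\mathbb Z_{>0}$. If $b=0$, then $R_{\mu\lambda}=vR_{\mu,s\lambda}$. If $b>0$, then*
$$R_{s\mu,s\lambda}=R_{\mu\lambda},\qquad R_{s\mu,\lambda}=R_{\mu,s\lambda}+(v-v^{-1})R_{\mu\lambda}. \tag{5}$$

*Proof.* Consider column vectors $(c_\mu)$ supported in finitely many sets $\nu-Q_+$ in our coset. Let $Z$ be the space of those with $c_{s\mu}=-vc_\mu$ when $b>0$, and $c_\mu=0$ when $b=0$.

For $a>0$, each $H_k(\mathfrak u^-,L(\lambda))$ is a sum of finite-dimensional $\mathfrak{sl}_2$-modules. The Hochschild–Serre spectral sequence has only two columns, and shows that the column $P_{\bullet\lambda}$ lies in $Z$.

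A maximal element of the support of a vector in $Z$ has $b>0$. So every vector in $Z$ is a locally finite combination of these columns. By (1), $RZ\subset\overline Z$.

Apply this to the vector with entries $1$ at $\lambda$ and $-v$ at $s\lambda$. We obtain the assertion for $b=0$, and for $b>0$ we obtain
$$R_{s\mu,\lambda}-R_{\mu,s\lambda}=vR_{s\mu,s\lambda}-v^{-1}R_{\mu\lambda}.$$
Now replace $(\mu,\lambda)$ by $(-s\lambda,-s\mu)$ and use (4). The left side is unchanged, and the right side becomes $vR_{\mu\lambda}-v^{-1}R_{s\mu,s\lambda}$. The two equations give (5). ∎

These lemmas prove (c). The case $a=0>b$ follows from the case $a>0=b$ by (4).

## 4. The vanishing theorem: proof of (d)

### 4.1 Passing to a torus

Suppose $m_x(\gamma)=1$. Put $n=|\gamma|$ and $T_\gamma=\mathbb G_m^n/\mathbb G_m$. The pullback of $\mathcal E_\gamma^x$ to ordered configurations descends to an open subset of $T_\gamma$. Let $G_\gamma^x$ be its intermediate extension to $T_\gamma$, normalized to be perverse of weight $0$. It is $S_\gamma$-equivariant. Put
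$$C_\gamma^x=R\Gamma_c(T_\gamma,G_\gamma^x)^{S_\gamma}.$$
By Artin vanishing, $C_\gamma^x$ lies in degrees $\ge0$. Its $H^0$ has weights $\le0$.

Let $\mathbf v$ be the class of $\overline{\mathbb Q}_\ell(1/2)$, so that $w(\mathbf v)=v$. Integration along the fibres $\mathbb G_m$ gives
$$[R\Gamma_c(U_\gamma,F_\gamma^x)]=(\mathbf v-\mathbf v^{-1})[C_\gamma^x],\qquad H^0_c(U_\gamma,F_\gamma^x)=H^0(C_\gamma^x)(1/2). \tag{6}$$
To prove (d), it therefore suffices to show that $C_\gamma^x$ is concentrated in degree $0$ and to compute its Euler characteristic.

Let $\mathcal K_\chi$ be the Kummer sheaf on $\mathbb G_m$ with monodromy $\chi$. Here $\chi$ ranges over roots of unity of order prime to the characteristic. "Almost all" means all but finitely many.

Compactify $T_\gamma$ to the permutohedral toric variety. It has one chart for each ordering of the points, with coordinates $u_k=t_k/t_{k+1}$. Let $\beta_k$ be the sum of the first $k$ colours. Since $t_a-t_b=t_b(u_a\cdots u_{b-1}-1)$ for $a<b$, near the divisor $u_k=0$ we have
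$$G_\gamma^x\cong\big(\mathcal K_{m_x(\beta_k)}(u_k)\boxtimes G'\big)\otimes(\text{a rank one sheaf lisse across }u_k=0). \tag{7}$$
Here $G'$ is a complex on the torus of the other coordinates.

### 4.2 Clean complexes

Call a complex $K$ on $\mathbb G_m$ *clean* if its direct image on $\mathbb P^1$ has zero stalk at $\infty$. Equivalently, the inertia representations at $\infty$ of its cohomology sheaves have no trivial subquotient. This property is preserved by duality, direct summands, perverse cohomology and perverse subquotients.

A clean perverse sheaf $K$ has $H^j_c(\mathbb G_m,K)=0$ for $j\ne0$. For any $K$ and almost all $\chi$, the complex $K\otimes\mathcal K_\chi$ is clean, and satisfies the same condition at $0$. Kummer twists preserve Euler characteristics. Applying these facts to the perverse cohomology sheaves shows that, for clean $K$,
$$\dim H_c^j(K)=\dim H_c^j(K\otimes\mathcal K_\chi)\quad\text{for all }j\text{ and almost all }\chi. \tag{8}$$

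Let $\xi\in\operatorname{Hom}(Q,\mathbb Z)$ satisfy $\xi(\gamma)=0$. It defines an $S_\gamma$-invariant character $\phi=\prod t_a^{\xi(\alpha_{(a)})}$ of $T_\gamma$. We have
$$G_\gamma^x\otimes\phi^*\mathcal K_\chi=G_\gamma^{x\chi},\qquad x\chi:=\big(q,(y_i\chi^{-\xi(\alpha_i)})\big),$$
and $m_{x\chi}(\beta)=m_x(\beta)\chi^{\xi(\beta)}$.

**Lemma 4.1.** *Suppose $\xi(\beta)\ge0$ whenever $0<\beta<\gamma$ and $m_x(\beta)=1$. Then $\phi_!G_\gamma^x$ is clean. So is any multiplicative $!$-convolution of complexes of this form.*

*Proof.* The hypothesis also holds for $x^{-1}$. By duality we may therefore treat $\phi_*$ instead.

Let $Y$ be the compactification, and let $\tilde\phi:T_\gamma\to Y\times\mathbb P^1$ be the graph of $\phi$. By proper base change it suffices to show that $\tilde\phi_*G_\gamma^x$ vanishes at each point $(u,\infty)$.

In a chart, $\phi=\prod u_k^{\xi(\beta_k)}$. If $(u,\infty)$ is in the closure of the graph, then $u_k=0$ for some $k$ with $\xi(\beta_k)<0$. By hypothesis $m_x(\beta_k)\ne1$.

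By the projection formula we may discard the lisse factor in (7). Let $\mathbb G_m$ scale $u_k$, and act on $\mathbb P^1$ with weight $\xi(\beta_k)$. The direct image is then equivariant with respect to the nontrivial Kummer sheaf $\mathcal K_{m_x(\beta_k)}$. Its stalk at the fixed point $(u,\infty)$ must vanish.

A convolution is the direct image of an external product under the product of the characters. The same argument applies on the product of the compactifications. ∎

### 4.3 Concentration in one degree

The following inequality is due to Kac [K].

**Lemma 4.2.** *Suppose $\gamma$ has connected support, $(\gamma,\alpha_i)\le0$ for all $i$, and $(\gamma,\gamma)<0$. Then $(\beta,\gamma-\beta)<0$ for $0<\beta<\gamma$.*

*Proof.* On the support of $\gamma$, write $\beta_i=c_i\gamma_i$ with $0\le c_i\le1$. Then
$$(\beta,\gamma-\beta)=\sum_ic_i(1-c_i)\gamma_i(\alpha_i,\gamma)+\tfrac12\sum_{i\ne j}(\alpha_i,\alpha_j)\gamma_i\gamma_j(c_i-c_j)^2.$$
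Both sums are nonpositive. If the second vanishes, all $c_i$ equal some $c\in(0,1)$. The first is then $c(1-c)(\gamma,\gamma)<0$. ∎

**Theorem 4.3.** *In case (d), $C_\gamma^x$ is concentrated in degree $0$ for generic $x\in\mathbb T_\lambda$.*

*Proof.* The linear form $(\lambda+\mu,\cdot)$ vanishes on $\gamma$. On every resonant $\beta$ with $0<\beta<\gamma$, it takes the value
$$(2\lambda-\gamma,\beta)=(\beta,\beta)-(\gamma,\beta)=-(\beta,\gamma-\beta)>0.$$
Take its real part, approximate it by a rational form vanishing on $\gamma$, and clear denominators. We obtain an integral $\xi$ with $\xi(\gamma)=0$ that is positive on all these $\beta$.

By Lemma 4.1, $(\phi_!G_\gamma^x)^{S_\gamma}$ is clean. By (8), $C_\gamma^x$ and $C_\gamma^{x\chi}$ have the same Betti numbers for almost all $\chi$.

For almost all $\chi$ we also have $m_{x\chi}(\beta)\ne1$ for every $0<\beta<\gamma$. By (7), the $!$- and $*$-extensions of $G_\gamma^{x\chi}$ to the compactification then agree. Its ordinary and compactly supported cohomology coincide, and Artin vanishing puts them in degree $0$. ∎

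### 4.4 The Euler characteristic

Write $\operatorname{eu}$ for Euler characteristic.

**Lemma 4.4.** *Let $\gamma$ be resonant, and let $x$ be generic of prime order $r>\max(2,|\gamma|)$. Then $\operatorname{eu}(C_\gamma^x)=\sum_{n\mid\gamma}\operatorname{mult}(\gamma/n)$.*

*Proof.* We compute over $\mathbb C$. Let $d_\beta$ be the Euler characteristic of the stalk of $F_\beta^x$ at a configuration whose points all coincide. It depends only on $q$. For $\lambda=\rho$ there is no monodromy about $0$, and $L(\rho)$ is trivial. So Lemma 2.1 gives
$$\mathsf D:=\sum_\beta d_\beta e^{-\beta}=\prod_{\alpha>0}(1-e^{-\alpha})^{\operatorname{mult}\alpha}.$$

Push forward to $T_\gamma/S_\gamma=U_\gamma/\mathbb G_m$ and integrate with respect to Euler characteristic. Allowing for the shift in dimension,
$$-\operatorname{eu}(C_\gamma^x)=\int_{D\in U_\gamma/\mathbb G_m}\frac1{|\operatorname{Stab}D|}\sum_{\omega\in\operatorname{Stab}D}\operatorname{str}\big(\omega,(F_\gamma^x)_D\big)\,d\operatorname{eu}.$$

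Fix $\omega$ of order $d$. A configuration fixed by $\omega$ consists of $k$ orbits of clusters. The clusters in these orbits have degrees $\beta_1,\dots,\beta_k$, with $\sum\beta_j=\gamma/d$.

The stalk is the tensor product of the stalks of the clusters, and $\omega$ permutes the factors cyclically with the Koszul sign rule. Indeed, the signs in the discriminant monodromies account for the shift $[|\gamma|]$. The rest of the local system has monodromy in the $r$-th roots of unity. It can only contribute a scalar of order dividing both $d$ and $r$, which is $1$. Hence the supertrace is $\prod_jd_{\beta_j}$.

The space of ordered $k$-tuples of distinct points of $\mathbb G_m/\langle\omega\rangle$, modulo scaling, has Euler characteristic $(-1)^{k-1}(k-1)!$. So $\omega$ contributes the coefficient of $e^{-\gamma/d}$ in
$$\frac1d\sum_{k\ge1}\frac{(-1)^{k-1}}k(\mathsf D-1)^k=\frac1d\log\mathsf D.$$
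This coefficient is $-\sum_{d\mid n\mid\gamma}\operatorname{mult}(\gamma/n)/n$. Exactly $n$ roots of unity have order dividing $n$, so summing over $\omega$ proves the lemma. ∎

Rule (d) follows, with $h=w(H^0(C_\gamma^x))$.

## 5. Isotropic roots: proof of (e)

The polynomials in (e) depend only on the subalgebra attached to the support of $\delta$. So assume that $\mathfrak g$ is affine. Fix $N$ and work modulo $z^{N+1}$.

Let $\mathbb T_c=\{(q,y):y^\delta=1\}$. It contains $\mathbb T_\lambda$, and its points satisfy $x^\delta=x$. We first prove an identity of Frobenius modules at general points of $\mathbb T_c$, and then specialize it.

### 5.1 Singular vectors

For $x\in\mathbb T_c$, singular vectors of $M^x$ of degree in $\mathbb Z\delta$ define endomorphisms of $M^x$, so they form an algebra. Put
$$\mathcal A_n=H^0(o^!\mathcal M^x_{n\delta})=H^0_c(U_{n\delta},F^x_{n\delta}).$$

**Lemma 5.1.** *The space $\mathcal A=\bigoplus\mathcal A_n$ is an algebra on which Frobenius acts by automorphisms. It is isomorphic to this algebra of singular vectors.*

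*Proof.* The sheaf $F_\beta^x$ is simple perverse. So adjunction and (3) give Frobenius-equivariant identifications
$$\operatorname{Hom}_{\overline{\mathbb F}}(\iota_*\mathcal M^x_\beta,\mathcal M^x_{\beta+n\delta})=\mathcal A_n\quad\text{for every }\beta, \tag{9}$$
compatible with factorization. Composition defines the product.

Put $M'^{\,x}=\bigoplus_\gamma\Phi_o(\mathcal M_\gamma^x)$. The sheaf $\mathcal M_\gamma^x$ is a quotient of the extension by zero in (FS2). So $M'^{\,x}$ is a quotient of $V^x$, compatibly with action and coaction. At a face with one cluster $\beta$ away from $0$, factorization identifies $\Phi_\sigma(\mathcal M_\gamma^x)$ with $\mathfrak f_\beta\otimes M'^{\,x}_{\gamma-\beta}$. Hence the action factors through $\mathfrak f$, and $M'^{\,x}$ is a quotient of $M^x$.

For every parameter $x$, formula (3) gives, over $\overline{\mathbb F}$,
$$[\mathcal L_\gamma^x]=\sum_\beta\operatorname{eu}(o^*\mathcal L_\beta^x)\,[\iota_*\mathcal M^{x^\beta}_{\gamma-\beta}]. \tag{10}$$
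Apply $\Phi_o$, and compare with the Euler–Poincaré formula for $\operatorname{Tor}^{\mathfrak f}(\mathbb C,L^x)$. Induction on $|\gamma|$ gives $\dim M'^{\,x}_\gamma=\dim\mathfrak f_\gamma$. Thus $M'^{\,x}=M^x$.

By (FS1), $\mathcal A_n$ is the common kernel of the coaction maps $M^x_{n\delta}\to\mathfrak f_\beta\otimes M^x_{n\delta-\beta}$ for $\beta>0$. Pairing the first factor with monomials turns these maps into the words in the $\epsilon_i$. So $\mathcal A_n$ is the space of singular vectors of degree $n\delta$.

Finally, the maps in (FS1) are natural. Hence $\Phi_o$ sends the morphisms (9) to the $\mathfrak f$-linear endomorphisms defined by these vectors. It respects composition. ∎

### 5.2 General critical parameters

Choose a very general critical weight $\lambda'$, so that $\mathbb T_{\lambda'}=\mathbb T_c$. We use the following theorem, valid in all affine types ([Ku]; [G, Theorem 1.1]).

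> The singular vectors of $M(\lambda')$ form a polynomial algebra $\mathsf A$ with $\operatorname{mult}(n\delta)$ generators of degree $n\delta$, and $\operatorname{ch}M(\lambda')=\operatorname{ch}\mathsf A\cdot\operatorname{ch}L(\lambda')$.

Thus the singular vectors account for all composition factors, and $M(\lambda')/\mathsf A_+M(\lambda')=L(\lambda')$. Comparing characters shows that $M(\lambda')$ is free over $\mathsf A$. The Koszul resolution gives
$$\sum_nP_{\lambda'-n\delta,\lambda'}z^n=\operatorname{Exp}\Big(-v\sum_{n\ge1}\operatorname{mult}(n\delta)z^n\Big), \tag{11}$$
and all other $P_{\mu\lambda'}$ vanish.

The equivalence (EK) commutes with tensoring by the one-dimensional module of weight $\delta$. So it preserves the algebra of singular vectors. Spreading out from the generic point, we find a dense open set $\Omega\subset\mathbb T_c$, stable under inversion, with two properties. Each $x\in\Omega$ is generic for $\lambda'$, and the singular vectors of $M^x$ form an algebra isomorphic to $\mathsf A$ in degrees $\le N\delta$.

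The Grothendieck ring of Frobenius modules is the group ring of their eigenvalues. Define $\operatorname{Exp}$ on it by $\operatorname{Exp}(cz^n)=(1-cz^n)^{-1}$ for one-dimensional $c$, extended so that sums go to products. It commutes with $w$.

**Lemma 5.2.** *Let $x\in\Omega$ have finite order, and put $V_n=[\operatorname{Gr}_0^WH^0(C_{n\delta}^x)]$. Then $\dim V_n=\operatorname{mult}(n\delta)$, and*
$$1+(\mathbf v-\mathbf v^{-1})\sum_{n\ge1}[C^x_{n\delta}]z^n=\operatorname{Exp}\Big((\mathbf v-\mathbf v^{-1})\sum_{n\ge1}V_nz^n\Big).$$

*Proof.* By Lemma 5.1, $\sum[\mathcal A_n]z^n=\operatorname{Exp}(\sum J_nz^n)$, where $J_n$ is the class of the indecomposables of $\mathcal A$ in degree $n$.

By (10) and (11), the geometric composition factors of $\mathcal M^x_{n\delta}$ are the sheaves $\iota_*\mathcal L^x_{(n-k)\delta}$, with multiplicities $\dim\mathcal A_k$. The evaluation map $\mathcal A_k\otimes\iota_*\mathcal M^x_{(n-k)\delta}\to\mathcal M^x_{n\delta}$ is injective on the open stratum of the support of its source. Its image therefore has $\mathcal A_k\otimes\iota_*\mathcal L^x_{(n-k)\delta}$ as a quotient. This exhausts the multiplicity. So, with Frobenius actions,
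$$[\mathcal M^x_{n\delta}]=\sum_k[\mathcal A_k]\,[\iota_*\mathcal L^x_{(n-k)\delta}]. \tag{12}$$

Apply $o^*$. Since $o^*\mathcal M^x_{n\delta}=0$ for $n>0$, we get $\sum[o^*\mathcal L^x_{n\delta}]z^n=\operatorname{Exp}(-\sum J_nz^n)$. By (11), $J_n$ is pure of weight $-1$ and has dimension $\operatorname{mult}(n\delta)$. Products of generators have weight $\le-2$. Hence (6) gives $J_n=\mathbf vV_n$.

Apply the same result to $x^{-1}$ and dualize. We get $\sum[o^!\mathcal L^x_{n\delta}]z^n=\operatorname{Exp}(-\mathbf v^{-1}\sum V'_nz^n)$, with $V_n'$ pure of weight $0$.

Now apply $o^!$ to (12). By (6), the left side of the asserted identity equals
$$\operatorname{Exp}\Big(\sum(\mathbf vV_n-\mathbf v^{-1}V_n')z^n\Big).$$
Pass to the quotient of the group of eigenvalues by $\mathbf v^2$. The left side becomes $1$, so $V_n$ and $V_n'$ have the same image. Both have weight $0$, and the quotient map is injective on eigenvalues of weight $0$. Hence $V_n=V_n'$. ∎

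### 5.3 Specialization

**Lemma 5.3.** *Let $B$ be an integer combination of classes of clean complexes on $\mathbb G_m$ over $\mathbb F$. Suppose that, for almost all $\chi$, we have $[R\Gamma_c(B\otimes\mathcal K_\chi)]=0$ over every finite extension on which $\mathcal K_\chi$ is defined. Then $[R\Gamma_c(B)]=0$ after a finite extension of $\mathbb F$.*

*Proof.* Let $S$ be a finite set containing $1$ and the exceptional $\chi$. Enlarge $\mathbb F$ so that their Kummer sheaves are defined. Trace functions over all finite extensions determine a class in the Grothendieck group [La, 1.1.2]. So Fourier inversion on the multiplicative groups of these fields gives
$$(\mathbf v^{-2}-1)B=\sum_{\chi\in S}[R\Gamma_c(B\otimes\mathcal K_\chi)]\,[\mathcal K_{\chi^{-1}}].$$
Expand in simple perverse sheaves and keep the geometrically constant terms. There are none on the left, by cleanness. On the right only $\chi=1$ remains. ∎

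**Proof of (e).** Choose a generic $x=(q,y)\in\mathbb T_\lambda$ such that $q$ lies in the image of $\Omega$.

If $\beta\le N\delta$ is resonant and not a multiple of $\delta$, then $(\lambda,\beta)=(\beta,\beta)/2>0$. So the real forms $\xi$ with $\xi(\delta)=0$ that are positive on these $\beta$ form a nonempty open cone in $\delta^\perp$.

We can choose an integral $\xi$ in this cone such that $x\chi\in\Omega$ for almost all $\chi$. Indeed, take a nonzero Laurent polynomial on the fibre of $\mathbb T_c$ over $q$ that vanishes outside $\Omega$, and let $\xi$ separate its monomials.

For $1\le n\le N$, put
$$K_n=(\phi_!G^x_{n\delta})^{S_{n\delta}},\qquad\mathcal V_n=\operatorname{Gr}^W_0\,{}^pH^0K_n.$$
These are clean by Lemma 4.1, and $R\Gamma_c(K_n\otimes\mathcal K_\chi)=C^{x\chi}_{n\delta}$.

For almost all $\chi$, ordinary and compactly supported cohomology agree on the twists of all subquotients of the ${}^pH^jK_n$. On these sheaves $H^0_c(-\otimes\mathcal K_\chi)$ is therefore exact and preserves purity. So $[R\Gamma_c(\mathcal V_n\otimes\mathcal K_\chi)]$ is the class $V_n$ of Lemma 5.2 for the parameter $x\chi$.

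Let $\operatorname{Log}$ be the inverse of $\operatorname{Exp}$. The coefficient of $z^n$ in
$$\operatorname{Log}\Big(1+(\mathbf v-\mathbf v^{-1})\sum_{k\ge1}c_kz^k\Big)$$
is a universal polynomial over $\mathbb Z[\mathbf v^{\pm1}]$, without constant term, in the symmetric powers of the $c_k$. Substitute $K_k$ for $c_k$. Interpret products as $!$-convolutions, and symmetric powers as the invariant summands of convolution powers. Subtract $(\mathbf v-\mathbf v^{-1})[\mathcal V_n]$, and call the result $B_n$.

By Lemma 4.1, $B_n$ is a combination of clean complexes. The functor $R\Gamma_c(-\otimes\mathcal K_\chi)$ sends convolutions to tensor products, compatibly with permutations. So Lemma 5.2 says that $[R\Gamma_c(B_n\otimes\mathcal K_\chi)]=0$ for almost all $\chi$.

By Lemma 5.3 this also holds for $\chi=1$. Applying $w$, Proposition 2.2 and (6) gives the identity in (e), with $h_n=w(R\Gamma_c(\mathcal V_n))$.

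The sheaf $\mathcal V_n$ is clean, perverse and pure of weight $0$. Its compactly supported cohomology thus lies in degree $0$ and has weights $\le0$. Hence $h_n\in\mathbb Z_{\ge0}[v]$. By (8), $h_n(1)=\operatorname{mult}(n\delta)$. ∎

This completes the proof of Theorem A.

## 6. Proof of Theorem B

Use the notation of §1.3.

**Step 1. The relations (5) hold for every simple reflection $s_\alpha$ of $W_\lambda$.**

If $\alpha$ is not a simple root of $\mathfrak g$, choose $i$ with $(\alpha,\alpha_i)>0$. Then $\alpha_i$ is not integral, since distinct simple roots of the integral root system have nonpositive inner product. So $s_i$ carries the positive integral roots of $\lambda$ to those of $s_i\lambda$, and lowers the height of $\alpha$. Lemma 3.1 and induction reduce the claim to Lemma 3.2.

**Step 2. A Hecke module.**

The block of $\lambda$ is indexed by $W_\lambda\lambda+\mathbb Z\delta$ [KK, DGK]. The matrices $P$ and $R$ respect blocks and are invariant under simultaneous shifts by $\delta$.

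Let $\mathcal N$ be the $\mathbb Z[v^{\pm1}]((z))$-module generated by symbols $e_\nu$, for $\nu$ in this block, with $ze_\nu=e_{\nu+\delta}$. It is free of finite rank. Define a semilinear involution fixing $z$ by $\overline{e_\nu}=\sum_{\nu'}R_{\nu\nu'}e_{\nu'}$. By (1),
$$b_\nu=\sum_{\nu'}(P^{-1})_{\nu\nu'}e_{\nu'}$$
is self-dual. By triangularity it is the unique self-dual element for which $b_\nu-e_\nu$ has all coefficients in $v\mathbb Z[v]$. At $v=1$ its coefficients are the multiplicities $[M(\nu'):L(\nu)]$.

For a simple reflection $s$ of $W_\lambda$, put
$$e_\nu\underline H_s=\begin{cases}e_{s\nu}+ve_\nu&\text{if }s\nu<\nu,\\ e_{s\nu}+v^{-1}e_\nu&\text{if }s\nu>\nu.\end{cases}$$
The relations (5) say that these operators commute with the involution.

**Step 3. The periodic module.**

We recall [So, §4, Theorem 4.3]. The periodic Hecke module has the alcoves as a basis. The element $A\underline H_s$ is $As+vA$ if $As$ lies on the positive side of the common wall, and $As+v^{-1}A$ otherwise.

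For a special point $\eta$, put $E_\eta=\sum_{w\in W(\Phi_\lambda)}v^{l(w)}(\eta+wA^+)$. The submodule generated by the $E_\eta$ has a unique Hecke-semilinear involution fixing them. The element $\underline P_A=\sum_Bp_{B,A}B$ is its unique self-dual element in $A+\sum_Bv\mathbb Z[v]B$.

Since $\lambda$ is antidominant, $As$ lies on the positive side of the common wall exactly when $\pi(As)<\pi(A)$. So $\pi_*:A\mapsto e_{\pi(A)}$ intertwines the operators $\underline H_s$. Its image spans $\mathcal N$, which is therefore a Hecke module.

**Step 4. Comparison of the involutions.**

The walls of $\eta+A^+$ through $\eta$ determine a finite standard parabolic subgroup $W_\eta\subset W_\lambda$. By regularity, $W_\eta$ acts simply transitively on the block modulo $\mathbb Z\delta$.

So the common $(v+v^{-1})$-eigenspace in $\mathcal N$ of the $\underline H_s$ with $s\in W_\eta$ is free of rank one, generated by $\pi_*E_\eta$. Hence $\overline{\pi_*E_\eta}=g_\eta\,\pi_*E_\eta$ for a scalar $g_\eta$.

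This scalar does not depend on $\eta$. Let $\underline H$ be the Kazhdan–Lusztig element of the longest element of $W_\eta$. Then $E_0\underline H$ is a nonzero combination of the $E_{\eta'}$ with $\eta'\in W_\lambda\eta$. Its coefficients lie in $\mathbb Z_{\ge0}[v^{\pm1}]$, and they are bar-invariant because $E_0\underline H$ is self-dual. Each $\pi_*E_{\eta'}$ is a power of $z$ times $\pi_*E_\eta$. Thus
$$(\pi_*E_0)\underline H=c\,\pi_*E_\eta,\qquad c=\overline c\ne0.$$
Applying the involution gives $g_\eta=g_0$.

We have $g_0\in1+z\mathbb Z[v^{\pm1}][[z]]$ and $g_0\overline{g_0}=1$. So there is a unique $a\in1+vz\mathbb Z[v][[z]]$ with $a=\overline a\,g_0$. The map $a\pi_*$ intertwines the two involutions. By uniqueness,
$$b_{\pi(A)}=a\,\pi_*\underline P_A. \tag{13}$$

**Step 5. Normalization.**

Set $v=1$ in (13) and multiply by $\prod_{k\ge1}(1-z^k)^{\operatorname{rk}\Phi}$. We obtain
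$$\sum_\nu[M^{\rm res}(\nu):L(\pi(A))]\,e_\nu=a'(z)\sum_Bp_{B,A}(1)\,e_{\pi(B)},$$
where the series $a'(z)$ does not depend on $A$.

Take $A=A^+$, for which $\underline P_A=E_0$. Arakawa and Fiebig [AF, Theorem 1.2] proved that, for antidominant $\lambda$, the multiplicity $[M^{\rm res}(\nu):L(\lambda)]$ is $1$ if $\nu\in W(\Phi_\lambda)\lambda$ and $0$ otherwise. Hence $a'=1$. ∎
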